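\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathsf{M}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spn}{span}

\title{Volume polynomials of matroids detect commutativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The basis generating polynomial of a matroid representable over a field is the volume polynomial of nef divisors on a projective variety. We prove that this property characterizes fields among division rings. Over every non-commutative division ring there is a representable matroid of rank $4$ whose basis generating polynomial is not even a limit of volume polynomials, in any characteristic. These matroids satisfy Ingleton's inequality, and they can be chosen to be algebraic. As applications, we obtain algebraic matroids whose Bergman classes are not limits of multiples of classes of irreducible varieties, and valuative functions that are non-negative on irreducible varieties over all fields but negative on a matroid.
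\end{abstract}

\maketitle

\section{Introduction}

A common way to prove an inequality for a representable matroid is to build a variety from the representation and apply a positivity theorem to it. One would like a principle that transfers such inequalities to all matroids. Ferroni and Fink \cite[Theorem~6.1]{FF} ruled out the simplest such principle. Their polytope of matroids has a vertex occupied only by non-representable matroids, so a valuative invariant can be non-negative on all representable matroids without being non-negative in general.

The geometric proofs, however, seldom use that the variety comes from a linear space. They apply to any irreducible variety, and their conclusions survive rescaling and passing to limits. The transfer principle that matters is therefore whether every matroid is, numerically, a \emph{limit of varieties}. This problem has two standard forms. Huh asked whether the Bergman class of every matroid is a limit of multiples of classes of irreducible subvarieties of the permutohedral variety; see \cite[Section~4.3]{Huh14} and the questions in \cite{Yu}. The second form is the realization problem for volume polynomials \cite{Huh26}. The basis generating polynomial of a matroid is always Lorentzian \cite{BH}. Is it a limit of volume polynomials of nef divisors, at least in some characteristic?

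The closest earlier results concern exact realizations. Yu \cite{Yu} proved that a matroid is algebraic if its Bergman fan is the support of a tropicalization. Grund, Huh, Micha\l ek, S\"uss and Wang \cite{GHMSW} proved that the supports of exactly realizable volume polynomials are the algebraic polymatroids. These arguments use the function field and do not pass to limits. The Hodge index theorem does pass to limits, and Babaee and Huh \cite{BaH} used it to find tropical cycles that cannot be approximated, but matroids satisfy it \cite{AHK}. Some Lorentzian polynomials are known not to be limits of volume polynomials \cite[Footnote~15]{BH}, \cite{Zeng}. We know of no published example that comes from a matroid. Meanwhile, volume polynomials have led to matroid inequalities whose proofs need a representation \cite{HMWX}.

Our main result, Theorem~\ref{thm:main}, answers both forms of the problem in the negative, over all fields at once. It says that \emph{a division ring is commutative if and only if the basis generating polynomials of all matroids representable over it are limits of volume polynomials}. The ground field may even vary along the approximating sequence. The counterexamples embed in a projective space over a division ring, so they satisfy Ingleton's inequality. They can also be chosen algebraic in any given positive characteristic. The obstruction is thus invisible to the known tests for exact realizability just described.

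The source of the obstruction is a quadric surface. Over a field, three skew lines in space lie on a quadric, and this quadric contains all their transversals. Over a non-commutative division ring the resulting incidence theorem fails. We show that Siu's inequality forces any approximating sequence of fourfolds to contain the quadric in an asymptotic sense, and that the non-commutative configuration leaves no room for it. The proof uses compactness and does not produce a small example.

Section~\ref{sec:prelim} recalls the tools and proves a second-order form of Fujita approximation. Section~\ref{sec:main} states the main theorem and describes the configuration of lines. Section~\ref{sec:limit} shows that equalities among intersection numbers force a limit of fourfolds to carry the exceptional divisors that a linear space would have. Section~\ref{sec:quadric} completes the proof. Section~\ref{sec:rep} contains the applications to algebraic matroids, Bergman classes and valuative functions.

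\section{Preliminaries}\label{sec:prelim}

We refer to \cite{Oxley} for matroids and to \cite{Laz} for divisors. Varieties are integral and defined over an algebraically closed field of any characteristic. Divisor classes are numerical classes. A \emph{model} of a projective variety is a normal projective variety with a birational morphism to it. We identify divisors and classes with their pullbacks to models.

\subsection{Volume polynomials}

The basis generating polynomial of a matroid $\M$ is $f_\M=\sum_{B}\prod_{e\in B}x_e$, where $B$ runs over the bases.

\begin{definition}
A form of degree $d$ is a \emph{volume polynomial} if it is a limit of polynomials $\frac1{d!}(x_1D_1+\dots+x_nD_n)^d$, where the $D_j$ are nef real classes on a $d$-dimensional projective variety. Both the variety and its ground field may change along the sequence.
\end{definition}

For every field $k$, this class contains the volume polynomials over $k$ of \cite{GHMSW,Huh26}. It is closed under limits, positive scaling and non-negative linear substitutions. We may always assume that the varieties are normal and that the $D_j$ are ample rational classes.

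\subsection{Divisors on fourfolds}\label{sec:facts}

We use the following standard facts. The first three hold in all characteristics; see \cite[Theorem~4.6]{BH}, \cite[Sections~1.6, 2.2 and~11.4]{Laz}, \cite{Takagi} and \cite{Cut}.

\smallskip
\noindent\emph{The Hodge index theorem.} If $x,x'$ are nef, the form $Q(u,w)=uwxx'$ has at most one positive eigenvalue. Hence, if $Q(h,h)>0$ and $Q(y,h)=0$, then $Q(y,y)\le0$ and
\begin{equation}\label{eq:CS}
Q(y,w)^2\le -Q(y,y)\left(\frac{Q(w,h)^2}{Q(h,h)}-Q(w,w)\right)\qquad\text{for all }w .
\end{equation}
Also, for nef $A,B,P$, the sequences $P^kA^{4-k}$ and $P^kA^{3-k}B$ are log-concave in $k$.

\smallskip
\noindent\emph{Siu's inequality.} The function $\vol$ is continuous, birationally invariant, and positive exactly on big classes. It does not decrease when a pseudoeffective class is added. For nef $A,B$ we have $\vol(A)=A^4$ and
\[\vol(A-B)\ge A^4-4A^3B .\]

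\noindent\emph{Fujita approximation.} Let $D$ be a big rational class and let $\varepsilon>0$. On some model, $D=P+Z$, where $P$ is a nef rational class, $Z$ is an effective $\mathbb Q$-Cartier divisor, and $P^4>\vol(D)-\varepsilon$.

\smallskip
\noindent\emph{Minima of divisors.} Let $Y,Y'$ be effective $\mathbb Q$-Cartier divisors. On the normalized blow-up of $\mathcal O(-mY)+\mathcal O(-mY')$, for $m$ sufficiently divisible, there is an effective $\mathbb Q$-Cartier divisor $\min(Y,Y')$. Its order along each prime divisor of each higher model is the minimum of the orders of $Y$ and $Y'$. Inequalities between expressions involving minima can therefore be checked on real numbers. The divisors $Y-\min(Y,Y')$ and $Y'-\min(Y,Y')$ are effective and have disjoint supports. If $G-Y$ and $G-Y'$ are nef, then so is $G-\min(Y,Y')$, because no curve lies in both supports.

\subsection{Approximation to second order}

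Let $A,B$ be nef rational classes on a projective fourfold, and put
\[a=A^4,\qquad b=A^3B,\qquad \kappa=A^2B^2/b,\qquad v(t)=\vol(A-tB).\]
We assume $a,b>0$. If $t\ge0$ and $v(t)>0$, an \emph{approximating sequence at $t$} consists of Fujita approximations $A-t_jB=P_j+Z_j$, with $t_j\ge t$ rational, $t_j\to t$ and $P_j^4\to v(t)$. Estimating $v'$ by log-concavity is the method behind the Diskant inequality of Boucksom, Favre and Jonsson \cite{BFJ}.

\begin{lemma}\label{lem:derivative}
The function $v$ is Lipschitz on $[0,\infty)$, and $\kappa t<1$ whenever $v(t)>0$. If $v(t)>0$ and $v'(t)$ exists, then for every approximating sequence at $t$,
\[-v'(t)\le4b(1-\kappa t)^3\qquad\text{and}\qquad \liminf_j P_j^2A^2\ge v(t)-\tfrac t4(2+\kappa t)\,v'(t).\]
\end{lemma}

\begin{proof}
Let $P$ be big and nef with $A-tB-P$ pseudoeffective. The numbers $b_k=P^kA^{3-k}B$ are positive and log-concave, and $b_1\le(1-\kappa t)b_0$. Hence $\kappa t<1$, $b_3\le b(1-\kappa t)^3$ and $b_2\ge(1+\kappa t)b_3$. It follows that
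\[P^2A^2-P^4=(A-P)P^2(A+P)\ge t(b_2+b_3)\ge t(2+\kappa t)b_3 .\]
For $h>0$, Siu's inequality gives $v(t+h)\ge\vol(P-hB)\ge P^4-4hb_3$. Letting $P$ run through an approximating sequence, we get
\[0\le v(t)-v(t+h)\le4h\liminf_jP_j^3B .\]
All the assertions follow.
\end{proof}

The next lemma finds a scale at which $A-tB$ has a nef part that looks like $A-tB$, to second order, on the surface $A^2$.

\begin{lemma}\label{lem:second}
Suppose that $0<t_0<t_1<a/(4b)$ and $\eta\log(t_1/t_0)>6b^2/a$. Then there are a rational $t\in[t_0,t_1]$ and a decomposition $A-tB=P+Z$ on a model, with $P$ nef and $Z$ an effective $\mathbb Q$-Cartier divisor, such that
\[P^2A^2>(A-tB)^2A^2-\eta t^2 .\]
\end{lemma}

\begin{proof}
Put $u(t)=v(t)-a+4bt$. Siu's inequality gives $u\ge0$, so $v>0$ on $[0,t_1]$. Along an approximating sequence at $t$, log-concavity gives $a^3P_j^4\le(A^3P_j)^4\le(a-bt)^4$. Therefore $u(t)\le6b^2t^2/a$.

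Suppose the conclusion fails. Then $\limsup_jP_j^2A^2\le a-2bt+\kappa bt^2-\eta t^2$ for every $t\in(t_0,t_1)$. Substituting $v=a-4bt+u$ in Lemma~\ref{lem:derivative}, we obtain
\[\eta t^2\le\tfrac t2u'-u+\tfrac\kappa4t^2u'\]
almost everywhere. Divide by $t^3$ and integrate:
\[\eta\log\frac{t_1}{t_0}\le\left[\frac u{2t^2}+\frac{\kappa u}{4t}\right]_{t_0}^{t_1}+\frac\kappa4\int_{t_0}^{t_1}\frac u{t^2}\,dt\le\frac{3b^2}a(1+\kappa t_1)\le\frac{6b^2}a .\]
This contradicts the hypothesis.
\end{proof}

\section{Matroids over division rings}\label{sec:main}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For a division ring $\DD$, the following are equivalent.
\begin{enumerate}[\normalfont(i)]
\item $\DD$ is commutative.
\item $f_\M$ is a volume polynomial for every matroid $\M$ representable over $\DD$.
\item $f_\M$ is a volume polynomial for every matroid $\M$ of rank $4$ representable over $\DD$.
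\end{enumerate}
\end{theorem}

That (i) implies (ii) is known: take the closure of a representing linear space in a product of projective lines \cite{AB}. That (ii) implies (iii) is trivial. From now on $\DD$ is non-commutative, and so it is infinite by Wedderburn's theorem.

Let $V$ be the right vector space $\DD^4$. We call its subspaces of dimension $1$, $2$ and $3$ \emph{points}, \emph{lines} and \emph{planes}. Two lines \emph{meet} if they span a plane, and they are \emph{skew} if they span $V$. For non-zero subspaces $F_1,\dots,F_4$, put $\langle F_1,F_2,F_3,F_4\rangle=1$ if $V$ has a basis whose $k$th vector lies in $F_k$, and put it equal to $0$ otherwise. By Rado's theorem, the value is $1$ exactly when
\begin{equation}\label{eq:rado}
\dim\sum_{k\in J}F_k\ge|J|\qquad\text{for all }J\subseteq\{1,2,3,4\}.
\end{equation}
For a finite set $\cF$ of non-zero subspaces with $V\in\cF$, define
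\[g_\cF=\frac1{4!}\sum_{F_1,\dots,F_4\in\cF}\langle F_1,F_2,F_3,F_4\rangle\,x_{F_1}x_{F_2}x_{F_3}x_{F_4}.\]

\begin{theorem}\label{thm:subspaces}
There is a finite set $\cF$ for which $g_\cF$ is not a volume polynomial.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:subspaces}]
Choose $K\ge4$ vectors in each $F\in\cF$, one at a time. Each new vector of $F$ is chosen outside every subspace that does not contain $F$ and is spanned by earlier vectors and members of $\cF$. This is possible because $\DD$ is infinite. Let $\M_K$ be the resulting matroid of rank $4$.

Replacing subspaces by chosen vectors, in the order of choice, preserves \eqref{eq:rado}. So four distinct elements chosen from $F_1,\dots,F_4$ form a basis exactly when $\langle F_1,F_2,F_3,F_4\rangle=1$. In $f_{\M_K}$, substitute $x_F/K$ for each variable chosen from $F$. The result tends to $g_\cF$ as $K\to\infty$. Hence $f_{\M_K}$ is not a volume polynomial for large $K$.
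\end{proof}

\subsection{The configuration}

The following lemma is the classical failure of Gallucci's theorem over a non-commutative division ring (see \cite[Chapter~14]{Coxeter} for that theorem), with infinitely many transversals.

\begin{lemma}\label{lem:config}
There are pairwise skew lines $U_1,U_2,U_3,U_4$ in $V$ with the following properties.
\begin{enumerate}[\normalfont(a)]
\item There are infinitely many pairwise skew lines $T_1,T_2,\dots$, each meeting all four $U_j$.
\item There is a line $S$ that meets $U_1,U_2,U_3$ and is skew to $U_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a basis $v_1,\dots,v_4$. For $\alpha,\beta\in\DD$ put
\[U(\alpha)=\spn(v_1+v_3\alpha,\ v_2+v_4\alpha),\qquad T(\beta)=\spn(v_1+v_2\beta,\ v_3+v_4\beta),\]
and put $U(\infty)=\spn(v_3,v_4)$. The lines in each family are pairwise skew, and $U(\infty)$ meets every $T(\beta)$. Comparing coordinates shows that $U(\alpha)$ meets $T(\beta)$ if $\alpha\beta=\beta\alpha$, and that they are skew otherwise.

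Choose $\alpha,\gamma\in\DD$ that do not commute. Let $U_1,\dots,U_4$ be $U(0),U(1),U(\infty),U(\alpha)$, and let $S=T(\gamma)$. In an infinite division ring every element has an infinite centralizer \cite[(13.10)]{Lam}. The lines $T(\beta)$ with $\beta$ commuting with $\alpha$ give (a).
\end{proof}

\section{Limits of fourfolds}\label{sec:limit}

In this section and the next we assume, for a contradiction, that every $g_\cF$ is a volume polynomial.

\subsection{The limit intersection form}

For each index $i=(\cF,n)$, choose a normal projective fourfold $X_i$ with ample rational classes $D_{F,i}$, for $F\in\cF$, whose intersection numbers are within $1/n$ of the numbers $\langle F_1,F_2,F_3,F_4\rangle$. Write $H_i=D_{V,i}$. Fix an ultrafilter on the indices that contains every set $\{(\cF,n):\cF\supseteq\cF_0,\ n\ge n_0\}$. Limits in $i$ are taken along it, and statements about $i$ are meant for almost all $i$. This construction is in the spirit of the globally valued fields of \cite{BYH}, but we use nothing from that theory.

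A \emph{nef element} is a family $x=(x_i)$ of nef classes on models of the $X_i$ such that $x_iH_i^3$ is bounded. By Siu's inequality, there is a constant $C$ such that $CH_i-x_i$ is big. Hence the intersection numbers of any four nef elements are bounded. An \emph{element} is a difference of two nef elements. The product of four elements is the limit of their intersection numbers. In particular, each non-zero subspace $F$ gives a nef element $D_F$, and
\[D_{F_1}D_{F_2}D_{F_3}D_{F_4}=\langle F_1,F_2,F_3,F_4\rangle .\]
We write $H=D_V$. The Hodge index theorem and \eqref{eq:CS} pass to the limit. For a homogeneous polynomial $q$ in elements, $q\equiv0$ means that the product of $q$ with every monomial of complementary degree in arbitrary elements is zero.

An \emph{effective element} is a family of effective $\mathbb Q$-Cartier divisors on models whose classes form an element. Its product with three nef elements is non-negative. We write $Y\le Y'$ if $Y'-Y$ is effective. Given effective elements $Y$ and $Y'$, there is a nef element $G$ with $G-Y$ and $G-Y'$ nef. Then $G-\min(Y,Y')$ is a nef element, so $\min(Y,Y')$ is again an effective element.

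\begin{remark}
The following picture explains the notation. If $\DD$ were a field, we could take a blow-up of $\mathbb P^4\supseteq V^*$, with $H$ the hyperplane class and $D_F$ the class of the projection to $F^*$. Then $H-D_F$ would be the exceptional divisor over the centre of this projection, which lies in the hyperplane at infinity. Lines of $V$ would correspond to lines at infinity, with the same incidences.
\end{remark}

\subsection{Equality cases}

The next two lemmas are forms of classical facts about equality in the Alexandrov--Fenchel inequality and about tangential bodies; see \cite[Section~7.6]{Schneider} and \cite{SvH}. We need them for the limit form, so we include proofs.

\begin{lemma}\label{lem:kernel}
Let $2\le m\le4$. Let $\Omega$ be a product of $4-m$ nef elements, and let $h$ be nef with $\Omega h^m>0$.
\begin{enumerate}[\normalfont(a)]
\item If $y$ is an element with $\Omega y^2\equiv0$ and $\Omega yh^{m-1}=0$, then $\Omega y\equiv0$.
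\item If $g$ is nef and $\Omega h^kg^{m-k}$ is independent of $k$, then $\Omega h\equiv\Omega g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We show by induction on $j$ that $\Omega yh^{m-1-j}x_1\cdots x_j=0$ for all nef $x_1,\dots,x_j$. Suppose this holds for some $j\le m-2$. Let $Q$ be the form given by $\Omega h^{m-2-j}\prod_{l\le j}(x_l+\varepsilon h)$, with $\varepsilon>0$. Then $Q(h,h)>0$ and $Q(y,h)=Q(y,y)=0$. By \eqref{eq:CS}, $Q(y,\cdot)=0$. Letting $\varepsilon\to0$ proves the claim for $j+1$.

(b) Put $y=h-g$. If $m=2$, then $\Omega y^2=0$. If $m>2$, induction on $m$ gives $\Omega hy\equiv0$ and $\Omega gy\equiv0$, so $\Omega y^2\equiv0$. In both cases (a) applies.
\end{proof}

For elements with rational classes, write $x\preccurlyeq x'$ if $x_i'-x_i+\delta_iH_i$ is big for some rationals $\delta_i\to0$. Such relations can be added. They imply that $x'-x\equiv Y$ for an effective element $Y$.

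\begin{lemma}\label{lem:tangential}
If $A,B$ are nef elements with rational classes and $A^4=A^3B=A^2B^2>0$, then $B\preccurlyeq A$.
\end{lemma}

\begin{proof}
Fix $0<s<1$, and use the notation of Lemma~\ref{lem:derivative} for $A_i,B_i$. Since $\kappa_i\to1$, we have $\kappa_is<1$ and
\[a_i-4b_i\int_0^s(1-\kappa_it)^3\,dt\longrightarrow A^4(1-s)^4>0 .\]
By Lemma~\ref{lem:derivative}, $v_i$ cannot reach zero on $[0,s]$. So $A_i-sB_i$ is big. As $s$ was arbitrary, there are rationals $s_i<1$ tending to $1$ with $A_i-s_iB_i$ big. Now add the big class $(1-s_i)(CH_i-B_i)$, for a suitable integer $C$.
\end{proof}

\subsection{Exceptional divisors}

\begin{lemma}\label{lem:nested}
If $e$ is a point contained in a subspace $F$, then $D_e\preccurlyeq D_F\preccurlyeq H$.
\end{lemma}

\begin{proof}
If $\dim F\ge2$, then $H^4=H^3D_F=H^2D_F^2=1$. Hence $D_F\preccurlyeq H$ by Lemma~\ref{lem:tangential}.

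Now let a line $L$ and a plane $p$ satisfy $L\cap p=e$. Put $A=D_L+D_p$ and $B=H+D_e$. From \eqref{eq:rado} we find
\[A^4=10,\quad A^3H=7,\quad A^3D_e=3,\quad A^2H^2=4,\quad A^2HD_e=3,\quad A^2D_e^2=0 .\]
Thus $A^4=A^3B=A^2B^2=10$, and so $H+D_e\preccurlyeq D_L+D_p$. Adding $D_p\preccurlyeq H$ gives $D_e\preccurlyeq D_L$, and adding $D_L\preccurlyeq H$ gives $D_e\preccurlyeq D_p$. Every line or plane through $e$ belongs to such a pair. Finally, $D_e\preccurlyeq D_L\preccurlyeq H$.
\end{proof}

For each point $e$, fix an effective element $B_e$ of class $(1+\delta)H-D_e$, where $\delta=(\delta_i)$ tends to zero.

\begin{proposition}\label{prop:min}
If a finite set $I$ of points spans $F$, then $\min_{e\in I}B_e\equiv H-D_F$.
\end{proposition}

\begin{proof}
Put $B_I=\min_{e\in I}B_e$. Choose $\delta\to0$ such that $(1+\delta)H-B_e$ is nef for all $e\in I$. Then $J=(1+\delta)H-B_I$ is nef. For each $e\in I$, the difference $J-D_e\equiv B_e-B_I$ is effective.

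We claim that $D_F-J$ is also equivalent to an effective element. By Lemma~\ref{lem:nested}, there are effective elements $Y\equiv H-D_F$ and $Y_e\equiv D_F-D_e$. Then $B'_e=Y+Y_e\equiv B_e$. Put
\[K_e=B_e'-\min(B_e,B_e'),\qquad K_e'=B_e-\min(B_e,B_e').\]
These two effective elements are equivalent and have disjoint supports, so $K_e^2\equiv0$. Moreover $0\le K_eH^3\le B_eH^3=0$. Lemma~\ref{lem:kernel}(a) gives $K_e\equiv0$. Since $Y\le B_e+K_e$ for every $e\in I$, the element $B_I+\sum_eK_e-Y$ is effective. It is equivalent to $D_F-J$, as claimed.

Consider a product $D_F^kJ^lH^{4-k-l}$. By the claim, it is at most $D_F^{k+l}H^{4-k-l}$, which is $0$ if $k+l>\dim F$ and $1$ otherwise. In the second case, choose independent points $e_1,\dots,e_l\in I$. The product is at least $D_F^kD_{e_1}\cdots D_{e_l}H^{4-k-l}=1$. So it depends only on $k+l$. Lemma~\ref{lem:kernel}(b), applied to $H+D_F$ and $H+J$, gives $J\equiv D_F$.
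\end{proof}

Whenever finitely many subspaces are under discussion, we fix a finite set $E$ of points such that each of them is spanned by points of $E$, and we put
\[B_F=\min\{B_e:e\in E,\ e\subseteq F\}.\]
Then $B_F\equiv H-D_F$ and $\min(B_F,B_G)\equiv H-D_{F+G}$. Also $B_G\le B_F$ when $F\subseteq G$. Consequently, if $G_1,\dots,G_k$ contain $F$, then
\begin{equation}\label{eq:strict}
B_F-\sum_jB_{G_j}+\sum_{j<l}\min(B_{G_j},B_{G_l})\quad\text{is effective}.
\end{equation}
Indeed, non-negative numbers $b_j$ satisfy $\sum_jb_j\le\max_jb_j+\sum_{j<l}\min(b_j,b_l)$. If the $G_j$ are distinct planes, the last sum in \eqref{eq:strict} is $\equiv0$.

\begin{lemma}\label{lem:relations}
Let $L$ be a line, $p$ a plane containing $L$, and $L'$ a line skew to $L$. Then:
\begin{enumerate}[\normalfont(a)]
\item $H^2D_L\equiv H^3$;
\item $HD_p\equiv H^2$;
\item $D_pD_L\equiv D_p^2$;
\item $D_LD_{L'}\equiv HD_L+HD_{L'}-H^2$.
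\end{enumerate}
\end{lemma}

\begin{proof}
For (a), (b) and (c), apply Lemma~\ref{lem:kernel}(b) with $(\Omega,h,g)$ equal to $(H^2,H,D_L)$, $(H,H,D_p)$ and $(D_p,H+D_p,H+D_L)$. The hypotheses follow from \eqref{eq:rado}. For (d), put $Y=\min(B_L,B_{L'})$. Then $Y\equiv0$, while $B_L-Y$ and $B_{L'}-Y$ have disjoint supports. So $B_LB_{L'}\equiv0$.
\end{proof}

\subsection{Removing a boundary}

Two effective divisors without common components meet non-negatively. In the limit we cannot simply discard common components, since what remains need not be an element. We truncate instead, much as in Kato's inequality for the Laplacian.

\begin{lemma}\label{lem:peel}
Let $Z,B,W$ be effective elements with $W\le cB$ for some integer $c$, and let $h,x$ be nef elements. Put $Z_r=\min(Z,rB)$ for $r\in\mathbb N$. Then
\[\lim_{r\to\infty}(Z-Z_r)Whx\ge0 .\]
\end{lemma}

\begin{proof}
We may assume $W\le B$. Write $W=W^+-W^-$ with $W^\pm$ nef. The sequences $Z_rW^\pm hx$ are non-decreasing and bounded, so the limit exists. If $H^2hx=0$, then $hx\equiv0$, because every nef element is dominated by a multiple of $H$. So assume $H^2hx>0$.

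Fix $r$, and put $Y=Z-Z_r$. For $s\in\mathbb N$, put $Y'=\min(Y,sW)$. Then $Y'\le Z_{r+s}-Z_r$, and hence
\[Y'Whx\ge-(Z_{r+s}-Z_r)W^-hx\ge-\varepsilon_r ,\]
where $\varepsilon_r$ does not depend on $s$ and tends to $0$ as $r\to\infty$.

Write $Y=Y^+-Y^-$ with $Y^\pm$ nef. The divisors $Y-Y'$ and $sW-Y'$ have disjoint supports. Using $0\le Y'\le Y$ and the Hodge index theorem, we get
\[s\,(Y-Y')Whx=YY'hx-Y'^2hx\ge-Y^-Yhx-\frac{(YHhx)^2}{H^2hx}.\]
The right-hand side does not depend on $s$. Letting $s\to\infty$ gives $YWhx\ge-\varepsilon_r$.
\end{proof}

\section{The missing quadric}\label{sec:quadric}

Take the lines of Lemma~\ref{lem:config} and put
\[A=D_{U_1}+D_{U_2}+D_{U_3}+D_{U_4}.\]
From \eqref{eq:rado} and Lemma~\ref{lem:relations},
\begin{equation}\label{eq:A}
A^4=204,\qquad A^3H=60,\qquad AH^2\equiv4H^3,\qquad 3AH\equiv\sum_{j<l}D_{U_j}D_{U_l}+6H^2 .
\end{equation}
Over a field, the four lines would lie on a quadric surface on which $A^2$ vanishes and $H^2$ does not. We first use the line $S$ to exclude such a surface. We then use the lines $T_k$ to show that the absence of this surface makes nef approximations of $A-tH$ too small.

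\subsection{There is no quadric}

\begin{proposition}\label{prop:noquadric}
For every effective element $Z$ and every nef element $x$,
\[ZxH^2\le31\,ZxA^2 .\]
\end{proposition}

\begin{proof}
Let $o$ be the point $U_1\cap S$. The line $U_4$ has at most one point in the plane $U_1+S$. Choose three other points of $U_4$, and join them to $o$ by lines $L_1,L_2,L_3$. Each $L_k$ meets $U_1$, $S$ and $U_4$, and spans three distinct planes with them. This is because $L_k\not\subseteq U_1+S$, and because $U_4$ is skew to both $U_1$ and $S$.

Choose $E$ for the point $o$, the lines $U_j,S,L_k$, and the planes that pairs of these lines span. Put $B=\sum_{e\in E}B_e$ and $Z_r=\min(Z,rB)$. For a quadratic polynomial $q$ in elements, define
\[\Gamma(q)=\lim_{r\to\infty}(Z-Z_r)\,x\,q .\]
The limit exists by monotonicity. The functional $\Gamma$ respects $\equiv$ and is non-negative on products of two nef elements. By Lemma~\ref{lem:peel}, it is also non-negative on the product of a nef element with any $B_F$, or with any divisor of the form \eqref{eq:strict}. Put
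\[d=\Gamma(H^2),\qquad m_L=\Gamma(HB_L)\quad\text{for each of our lines }L .\]
One should think of the degree of a surface and its multiplicities along lines.

\smallskip
\noindent\emph{Step (i): two inequalities.} Both express B\'ezout's theorem, as in the degree reduction arguments of incidence geometry \cite{GK}. First, suppose that $L$ meets the lines $G_1,G_2,G_3$ and that the planes $p_j=L+G_j$ are distinct. We claim that
\begin{equation}\label{eq:bezout1}
2m_L\ge m_{G_1}+m_{G_2}+m_{G_3}-d .
\end{equation}
For a line $G$ in a plane $p$, Lemma~\ref{lem:relations}(c) gives $\Gamma(D_GB_p)=d-m_G-\Gamma(D_p^2)$. Since $\Gamma(D_{G_j}B_{p_j})\ge0$, it follows that $\Gamma(D_LB_{p_j})\ge m_{G_j}-m_L$. On the other hand, \eqref{eq:strict} gives
\[\sum_j\Gamma(D_LB_{p_j})\le\Gamma(D_LB_L)=d-m_L-\Gamma(D_L^2)\le d-m_L .\]
This proves \eqref{eq:bezout1}.

Second, if $G_1,\dots,G_k$ are distinct lines through $o$, then
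\begin{equation}\label{eq:bezout2}
m_{G_1}+\dots+m_{G_k}\le d .
\end{equation}
To see this, multiply \eqref{eq:strict}, with $F=o$, by $H$. The minima disappear by Lemma~\ref{lem:relations}(b), and $\Gamma(HB_o)=d-\Gamma(HD_o)\le d$.

\smallskip
\noindent\emph{Step (ii): the part away from $B$.} Put $\varepsilon=\Gamma(A^2)$. For $j\ne l$, Lemma~\ref{lem:relations}(d) gives
\[d-m_{U_j}-m_{U_l}=\Gamma(D_{U_j}D_{U_l})\in[0,\varepsilon/2].\]
Applying this to the three pairs among any three of the lines, we get $m_{U_j}\ge(d-\varepsilon)/2$ for all $j$. Now apply \eqref{eq:bezout1} to $S$ and $U_1,U_2,U_3$, and then to $L_k$ and $U_1,S,U_4$. We obtain
\[m_S\ge\frac{d-3\varepsilon}4,\qquad m_{L_k}\ge\frac{d-7\varepsilon}8 .\]
The five lines $U_1,S,L_1,L_2,L_3$ pass through $o$. By \eqref{eq:bezout2}, $d\ge(9d-31\varepsilon)/8$. That is, $\Gamma(H^2)\le31\,\Gamma(A^2)$.

\smallskip
\noindent\emph{Step (iii): the part along $B$.} It remains to show that $Z_rxH^2\le Z_rxA^2$ for each $r$. By taking successive minima, we can write $Z_r$ as a sum of effective elements $Y$, each satisfying $Y\le rB_e$ for some $e\in E$. Fix one of them.

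Let $U$ be one of the lines $U_j$ that does not contain $e$, and put $B'=\min(B_e,B_U)$. Since $U+e$ is a plane, $HB'\equiv0$. Write $Y=Y_1+Y_2$, where $Y_1=\min(Y,rB')$. From $0\le Y_1\le rB'$ we get $HY_1\equiv0$. From $Y_2\le r(B_e-B')$ we see that the support of $Y_2$ is disjoint from that of $B_U-B'$. Therefore
\[HYB_U\equiv HY_2(B_U-B')+HY_2B'\equiv0 .\]
At least two lines $U_j,U_l$ do not contain $e$. Lemma~\ref{lem:relations}(d) now gives $YxH^2=YxD_{U_j}D_{U_l}\le YxA^2$.
\end{proof}

\subsection{The transversals}

\begin{proposition}\label{prop:deficit}
Let $0<t\le1/200$. If $A-tH\equiv P+Z$, with $P$ nef and $Z$ effective, then
\[P^2A^2\le(A-tH)^2A^2-\frac{t^2}{279}.\]
\end{proposition}

\begin{proof}
Put $d=PH^3$, $\zeta=ZH^3=4-t-d$ and $\mu=\max(t/3-\zeta,0)$. The main point is the inequality
\begin{equation}\label{eq:loss}
P^2H^2\le d^2-\mu^2 .
\end{equation}
If $d=0$, then $P\equiv0$ and $\mu=0$, so \eqref{eq:loss} holds. Assume $d>0$.

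\smallskip
\noindent\emph{Step (i): one transversal.} Let $T$ be one of the lines $T_k$. The four planes $p_j=T+U_j$ are distinct. By \eqref{eq:strict}, the element
\[B_T-\sum_jB_{p_j}\equiv\sum_jD_{p_j}-3H-D_T\]
is equivalent to an effective one. Multiplying by $D_T^2P$, we get
\[3HD_T^2P\le\sum_jD_{p_j}D_T^2P\le\sum_jD_{p_j}D_T^2(A-tH)=4(3-t).\]
Here we used that $D_{p_j}D_T^2D_{U_l}$ equals $1$ for $l\ne j$ and $0$ for $l=j$. It follows that $d-HD_T^2P\ge t/3-\zeta$.

Apply \eqref{eq:CS} to the form given by $HD_T$, with $h=H$, $y=H-D_T$ and $w=P$. We have $Q(h,h)=1$ and $Q(y,y)=-1$. By Lemma~\ref{lem:relations}(a), $Q(y,h)=0$, $Q(w,h)=d$ and $Q(y,w)=d-HD_T^2P$. Hence
\begin{equation}\label{eq:oneT}
P^2HD_T\le d^2-\mu^2 .
\end{equation}

\noindent\emph{Step (ii): many transversals.} Put $\overline D=\frac1N\sum_{k\le N}D_{T_k}$ and $y=H-\overline D$. Then $H^2y\equiv0$. The product $HD_{T_j}D_{T_k}D_{T_l}$ equals $1$ unless $j=k=l$, in which case it is $0$. Thus $H\overline D{}^3=1-N^{-2}$, and so
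\[H\overline Dy^2=-Hy^3=-N^{-2}.\]
We apply \eqref{eq:CS} twice, with $h=H$ and $w=P$. For the form given by $H\overline D$, it yields $|HP\overline Dy|\le d/N$. Hence $-HPy^2=HP\overline Dy\le d/N$. For the form given by $HP$, it then yields
\[(P^2Hy)^2\le\frac dN\cdot\frac{(P^2H^2)^2}d .\]
So $P^2H\overline D\to P^2H^2$ as $N\to\infty$. Averaging \eqref{eq:oneT} proves \eqref{eq:loss}.

\smallskip
\noindent\emph{Step (iii): conclusion.} By \eqref{eq:A} and \eqref{eq:loss},
\[ZPH^2=(4-t)d-P^2H^2\ge\zeta d+\mu^2\ge\mu^2 .\]
Proposition~\ref{prop:noquadric}, with $x=P$, gives $ZPA^2\ge\mu^2/31$. With $x=A$, it gives $31\,ZA^3\ge ZAH^2=4\zeta$. Together with the last relation in \eqref{eq:A}, it also gives
\[ZA^2H\le\tfrac16ZA^3+2ZAH^2\le63\,ZA^3 .\]
Since $t\le1/200$, we get $Z(A-tH)A^2\ge\frac12ZA^3\ge2\zeta/31$. Finally, $\mu^2\ge t^2/9-2t\zeta/3$, and therefore
\[(A-tH)^2A^2-P^2A^2=Z(A-tH)A^2+ZPA^2\ge\frac{2\zeta+\mu^2}{31}\ge\frac{t^2}{279}.\qedhere\]
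\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subspaces}]
Let $\tau_1=1/200$ and $\eta=1/300$. Choose $\tau_0>0$ with $\eta\log(\tau_1/\tau_0)>106$. By \eqref{eq:A}, $6(A^3H)^2/A^4<106$ and $\tau_1<A^4/(4A^3H)$. So Lemma~\ref{lem:second} applies to $A_i$ and $H_i$ on the interval $[\tau_0,\tau_1]$. It gives decompositions $A_i-t_iH_i=P_i+Z_i$ with $t_i\in[\tau_0,\tau_1]$.

The $P_i$ form a nef element $P$, since $P_iH_i^3\le A_iH_i^3$, and the $Z_i$ form an effective element $Z$. With $t=\lim t_i\ge\tau_0$, we have $A-tH\equiv P+Z$ and
\[P^2A^2\ge(A-tH)^2A^2-\frac{t^2}{300}.\]
This contradicts Proposition~\ref{prop:deficit}. Hence some $g_\cF$ is not a volume polynomial.
\end{proof}

\section{Representability}\label{sec:rep}

\subsection{Algebraic matroids}

\begin{corollary}\label{cor:algebraic}
For every prime $p$ there is a matroid $\M$ of rank $4$ that is algebraic over $\overline{\mathbb F}_p$ and multilinear over $\mathbb C$, and for which $f_\M$ is not a volume polynomial over any field.
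\end{corollary}

\begin{proof}
Let $\DD$ be the endomorphism algebra of a supersingular elliptic curve over $\overline{\mathbb F}_p$. It is a quaternion division algebra over $\mathbb Q$. Matroids representable over $\DD$ are algebraic over $\overline{\mathbb F}_p$ \cite{BCD}. They are multilinear over $\mathbb C$ because $\DD\otimes\mathbb C$ is the algebra of $2\times2$ matrices. Now apply Theorem~\ref{thm:main}.
\end{proof}

By \cite{GHMSW}, the bases of this matroid form the support of an exactly realizable volume polynomial. The obstruction lies in the values of the coefficients.

\begin{remark}
Setting a variable to zero preserves volume polynomials. So does differentiation, by Bertini's theorem. Hence, if $f_\M$ is not a volume polynomial, the same holds for every matroid that has $\M$ as a minor. In particular, there are examples in every rank $r\ge4$.
\end{remark}

\subsection{Bergman classes}

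A loopless matroid $\N$ of rank $5$ on a set $E$ has a Bergman class $\Delta_\N$, which is a $4$-dimensional class on the permutohedral variety $X_E$. The Chow groups of $X_E$ do not depend on the ground field. Each non-empty $J\subseteq E$ gives a nef class $h_J$, and $h_E-h_J$ is represented by an effective divisor disjoint from the torus. Backman, Eur and Simpson \cite[Theorem~5.2.4]{BES} proved that $h_{J_1}h_{J_2}h_{J_3}h_{J_4}\cdot\Delta_\N$ equals $1$ if $\rk\bigcup_{k\in I}J_k\ge|I|+1$ for every non-empty $I\subseteq\{1,2,3,4\}$, and equals $0$ otherwise.

Let $\cF$ be as in Theorem~\ref{thm:subspaces}, and let $\N$ be obtained by adding a coloop to one of the matroids $\M_K$ of Section~\ref{sec:main}. For $F\in\cF$, let $J_F$ consist of the coloop and the elements chosen from $F$. For $\tau=(F_1,\dots,F_4)\in\cF^4$, put $h_\tau=\prod_kh_{J_{F_k}}$. Then \eqref{eq:rado} gives
\begin{equation}\label{eq:dragon}
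h_\tau\cdot\Delta_\N=\langle\tau\rangle .
\end{equation}

\begin{theorem}\label{thm:bergman}
Over every non-commutative division ring there is a representable matroid $\N$ of rank $5$ such that $\Delta_\N$ is not a limit of positive multiples of classes of irreducible subvarieties of $X_E$, over any fields. For any given prime $p$, one can choose $\N$ to be algebraic over $\overline{\mathbb F}_p$.
\end{theorem}

\begin{proof}
Suppose that $\lambda_n[Y_n]\to\Delta_\N$. The classes $\lambda_n^{1/4}h_{J_F}$ are nef on $Y_n$. By \eqref{eq:dragon}, their volume polynomials converge to $g_\cF$, which is impossible. For the last assertion, choose $\DD$ as in Corollary~\ref{cor:algebraic}.
\end{proof}

Thus Huh's question has a negative answer even for algebraic matroids. In particular, Yu's necessary condition \cite{Yu} for realizing a multiple of a Bergman fan is not sufficient.

\subsection{Valuative functions}

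The Bergman classes of the loopless Schubert matroids of rank $5$ form a basis of the group of $4$-dimensional classes on $X_E$ \cite{Hampe}. The coordinates of a Bergman class in this basis are those that Ferroni and Fink use to define their polytope of labelled matroids \cite[Sections~2 and~5.1]{FF}. An irreducible fourfold $Y\subseteq X_E$ therefore gives a point in the ambient space of that polytope, and every valuative function has a value at $Y$. When $Y$ is the closure of a linear space, this is the value at its matroid.

\begin{corollary}\label{cor:valuative}
Let $\N$ be the matroid in \eqref{eq:dragon}. There is a valuative function that is negative at $\N$, and non-negative at every irreducible fourfold in $X_E$ that meets the torus, over every field.
\end{corollary}

\begin{proof}
Volume polynomials form a closed set that does not contain $g_\cF$. So there is an $\varepsilon>0$ such that any nef classes indexed by $\cF$, on any fourfold, have intersection numbers at $\ell^1$-distance at least $\varepsilon$ from $(\langle\tau\rangle)_\tau$. For a class $\Delta$, put $\deg\Delta=h_E^4\cdot\Delta$ and
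\[\varphi(\Delta)=\sum_{\langle\tau\rangle=1}(\deg\Delta-h_\tau\cdot\Delta)+\sum_{\langle\tau\rangle=0}h_\tau\cdot\Delta-\varepsilon\deg\Delta .\]
This is linear in $\Delta$, so it defines a valuative function. By \eqref{eq:dragon}, $\varphi(\Delta_\N)=-\varepsilon$.

If $Y$ meets the torus, then $\deg Y>0$ and $0\le h_\tau\cdot Y\le\deg Y$. The two sums therefore add up to $\deg Y$ times the distance from $(h_\tau\cdot Y/\deg Y)_\tau$ to $(\langle\tau\rangle)_\tau$. Hence $\varphi(Y)\ge0$.
\end{proof}

\section{Final remarks and questions}

\subsection{Small examples}

Our proof gives no useful bound on the size of the matroids. The scale $\tau_0$ is extremely small, and the number of transversals needed grows as $\tau_0$ shrinks. In degree $2$, every Lorentzian polynomial is a volume polynomial \cite{HHMWW}. Only one smaller rank is left.

\begin{question}
Is there a matroid of rank $3$ whose basis generating polynomial is not a volume polynomial over any field?
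\end{question}

\subsection{Which matroids are limits of varieties?}

Theorem~\ref{thm:bergman} shows that limits of varieties remember the commutative law, which algebraic matroids need not do. This suggests that limits might contribute nothing new.

\begin{question}
Suppose that $\Delta_\M$ is a limit of multiples of classes of irreducible subvarieties over an algebraically closed field $k$. Must $\M$ be representable over $k$?
\end{question}

\subsection{Isomorphism classes}

The function in Corollary~\ref{cor:valuative} depends on the labelling of the ground set. Averaging it over relabellings need not preserve the negative value.

\begin{question}
Is there a valuative \emph{invariant} that is non-negative on all irreducible varieties meeting the torus, but negative at some matroid?
\end{question}

\end{document}
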